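\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algpseudocode}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator*{\argmin}{argmin}

\title{Optimal coordinate and incremental gradient methods\\ under random permutations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study first-order methods that visit $m$ blocks of variables, or $m$ component functions, in a freshly shuffled order in every pass. Our main result is that ordinary block coordinate descent with stepsizes $1/L_i$, run in this way on any smooth convex function, obeys the complexity bounds of independent sampling up to an absolute constant. The general bounds previously known to us lose a polynomial factor in $m$. The proof applies a correction resembling the prediction step of Lan and Zhou's randomized primal-dual gradient method to the comparison point instead of the iterate. We then show that the optimal accelerated rates also survive shuffling. Coordinate methods need $\cO(\sigma^{-1/2}\log(1/\epsilon))$ passes, where $\sigma$ is the normalized modulus of strong convexity. Incremental gradient methods need $\cO((m+\sqrt{m\kappa})\log(1/\epsilon))$ component gradients, where $\kappa$ is the condition number. Both bounds are free of the dimension and of further logarithmic factors.
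\end{abstract}

\section{Introduction}
This paper concerns the convex program
\begin{equation}\label{cp}
f^*:=\min_{x\in\R^n} f(x),
\end{equation}
whose variables are divided into $m$ blocks. The function $f$ is convex and differentiable, and its set $X^*$ of minimizers is nonempty. For some $L_1,\dots,L_m>0$ it satisfies
\begin{equation}\label{smooth}
f(x+u_i)\le f(x)+\langle\nabla f(x),u_i\rangle+\tfrac{L_i}{2}\|u_i\|^2
\end{equation}
for all $x$ and all $u_i$ supported on block $i$. The natural norm is $\|x\|_L^2:=\sum_iL_i\|x_i\|^2$. For linear rates we assume that, for some $\sigma\in(0,1]$,
\begin{equation}\label{growth}
f(x)-f^*\ge\tfrac{\sigma}{2}\min_{x^*\in X^*}\|x-x^*\|_L^2\qquad\forall x\in\R^n.
\end{equation}
This holds if $f$ is $\sigma$-strongly convex with respect to $\|\cdot\|_L$.

Coordinate descent repeats the step $x\leftarrow x-L_i^{-1}\nabla_if(x)$. We call $m$ such steps a pass. For indices drawn independently and uniformly, Nesterov \cite{Nes12} showed that the error of a strongly convex problem is reduced by a factor $\epsilon$ in
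\begin{equation}\label{iid}
\cO\{\sigma^{-1}\log(1/\epsilon)\}
\end{equation}
passes, and that acceleration replaces $\sigma^{-1}$ by $\sigma^{-1/2}$. A fixed cyclic order can be slower by a factor of order $m^2$ \cite{SY21}. Implementations often take a third route and draw a new random permutation for every pass. Whether this \emph{random-permutation coordinate descent} (RPCD) satisfies \eqref{iid} is a long-standing question; see \cite{Wri15,LW19,SY21}. The difficulty is that within a pass the iterate depends on which blocks have been used, and those blocks cannot be sampled again.

The sharp results known to us concern structured quadratic functions \cite{LW19,WL20,GOVW20,KLY25}. For general quadratics, Sun, Luo and Ye \cite{SLY20} analyze the expected iterate rather than the expected error. Oswald and Zhou \cite{OZ17} obtain \eqref{iid} multiplied by $(1+L_f)^2$, where the Lipschitz constant $L_f$ of $\nabla f$ with respect to $\|\cdot\|_L$ can be as large as $m$. For nonquadratic $f$ we know only bounds that hold for every order, such as \cite{BT13}, and these also lose a power of $L_f$ or $m$. The matrix arithmetic-geometric mean inequality that Recht and R\'e \cite{RR12} proposed for such comparisons is false \cite{LL20}.

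The same question arises for the finite sum
\begin{equation}\label{fs}
\Psi^*:=\min_{x\in\R^n}\Big\{\Psi(x):=\textstyle\sum_{i=1}^mf_i(x)+h(x)\Big\}.
\end{equation}
Here each $f_i$ is convex with an $\ell$-Lipschitz gradient, and $h$ is a proper closed convex function with an easy proximal mapping. Suppose that $\Psi$ is $\mu$-strongly convex and put $\kappa:=m\ell/\mu$. With independent sampling, the randomized primal-dual gradient (RPDG) method of Lan and Zhou \cite{LZ15} attains the optimal bound
\begin{equation}\label{opt}
\cO\{(m+\sqrt{m\kappa})\log(1/\epsilon)\}
\end{equation}
on the number of component gradients. Under reshuffling, the general bounds in \cite{HYMY21,MSR23} are no better than $\cO\{m\kappa\log(1/\epsilon)\}$. The accelerated full-gradient method, which is indifferent to the order, needs $\cO\{m\sqrt\kappa\log(1/\epsilon)\}$. Shamir \cite{Sha16} obtained an unaccelerated guarantee without replacement for regularized least squares.

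We make three contributions. Firstly, we prove that RPCD, without any modification, satisfies \eqref{iid} for every $f$ as above, and that it has the usual $\cO(1/k)$ rate when \eqref{growth} fails. A damped variant gives \eqref{iid} in the presence of a separable nonsmooth term. Secondly, we construct a coordinate method that follows random permutations and needs $\cO\{\sigma^{-1/2}\log(1/\epsilon)\}$ passes. Thirdly, we attain \eqref{opt} under reshuffling. The last two bounds improve on the accelerated full-gradient method by a factor of up to $\sqrt m$, and they are optimal in the sense of Subsection~\ref{sec:lower}.

Our arguments can be described in terms of the game between a buyer and $m$ suppliers in \cite{LZ15}, a paper that samples independently throughout. Some of our steps resemble its prediction step and its interpretation of a gradient as a proximal step on a conjugate function. The new ingredient is Lemma~\ref{lem:transport}, which transfers the moves of the players who have already acted to those who have not. The other tools are borrowed.
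\begin{itemize}
\item Lemma~\ref{lem:mart} is a martingale form of the expected overapproximations in \cite{RT16}. A comparison point that moves along the permutation appears, in a different form, in \cite{MKR20}.
\item Our outer acceleration scheme is a version of RECAPP \cite{CJJS22}, which refines \cite{LMH15} by the debiasing device of \cite{BG15}.
\item For \eqref{fs} we use the gradient estimator of \cite{JZ13} and the exchange argument of \cite{NJN19,SKM21}. That argument relies on nonexpansive steps, which coordinate steps on a nonquadratic function need not be.
\end{itemize}

Section~\ref{sec:cd} presents the results on coordinate descent and Section~\ref{sec:acc} the optimal methods. The main proofs are collected in Section~\ref{sec:analysis}, and Section~\ref{sec:end} lists what remains open.

\medskip
\noindent{\bf Notation and terminology.}
The norm $\|\cdot\|$ is Euclidean. For $S\subseteq\{1,\dots,m\}$, the vector $x_S\in\R^n$ agrees with $x$ on the blocks in $S$ and vanishes elsewhere. We write $x_i:=x_{\{i\}}$ and $\nabla_if(x):=(\nabla f(x))_i$. Each pass has its own uniformly random permutation $\pi=(\pi_1,\dots,\pi_m)$, independent of the past. At step $s$ a method may evaluate $\nabla_{\pi_s}f$, or $\nabla f_{\pi_s}$, at one point. A pass that is abandoned early counts as a whole pass. We put
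\[
R_t:=\{\pi_{t+1},\dots,\pi_m\},\qquad N:=\lceil m/2\rceil,
\]
so that $N-1<m/2\le N$. A sequence $\xi^1,\xi^2,\dots$ is \emph{predictable} if $\xi^s$ is determined by $\pi_1,\dots,\pi_{s-1}$. The target accuracy $\epsilon$ lies in $(0,1/2]$.

\section{Coordinate descent under random permutations}\label{sec:cd}
In this section we state the convergence properties of RPCD and of an anchored variant that is needed for acceleration.

\subsection{Preliminaries: the game and the prediction step}\label{sec:game}
Let $J_f$ be the conjugate of $f$. Then \eqref{cp} is the game $\min_x\max_g\{\langle x,g\rangle-J_f(g)\}$, in which $m$ players own the blocks of $x$ and one opponent sets the price $g$. We recall two observations of \cite{LZ15}.

The first is that the opponent's proximal step is a gradient evaluation. Suppose the current price is $\nabla f(w)$, the opponent faces the point $\tilde x$, and the Bregman distance of $J_f$ has weight $\tau$. Then the new price is $\nabla f((\tilde x+\tau w)/(1+\tau))$.

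The second is the prediction step. Suppose one of $k$ equally likely players makes its move $\xi_i$. Then $k\xi_i$ is an unbiased prediction of the simultaneous move of all $k$ players.

After $t$ steps of a pass, the prediction covers only the players in $R_t$. Thus the method controls $\nabla f(x^t)$ only on $R_t$, whereas comparing $x^t$ with a fixed point $z$ involves every block. We will add to $z$ a sum of prediction errors, chosen so that the perturbed point agrees with $x^t$ \emph{exactly} outside $R_t$. Prediction errors have mean zero, so the perturbation raises $\E f$ only by a second-order term.

\subsection{Convergence of the RPCD method}
\begin{algorithm}[h]
\caption{One pass of RPCD from $x$}\label{alg:rpcd}
\begin{algorithmic}
\State Set $x^0=x$ and draw $\pi$.
\For{$s=1,\dots,m$}
\State $x^s=x^{s-1}-L_{\pi_s}^{-1}\nabla_{\pi_s}f(x^{s-1})$.
\EndFor
\State Return $x^+=x^m$.
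\end{algorithmic}
\end{algorithm}

The next theorem says that one pass achieves a fixed fraction of the progress of an exact proximal point step.

\begin{theorem}\label{thm:rpcd}
For every $x$, the output of Algorithm~\ref{alg:rpcd} satisfies
\begin{equation}\label{onepass}
\E f(x^+)\le\tfrac56f(x)+\tfrac16\min_z\big\{f(z)+3\|z-x\|_L^2\big\}.
\end{equation}
Let $x^{(k)}$ be the point reached from $x^{(0)}$ after $k\ge1$ passes.
\begin{itemize}
\item[a)] If the set $\{x:f(x)\le f(x^{(0)})\}$ has diameter at most $D$ in $\|\cdot\|_L$, then
\[
\E f(x^{(k)})-f^*\le\frac{72D^2}{k+11}.
\]
\item[b)] If \eqref{growth} holds, then
\[
\E f(x^{(k)})-f^*\le(1-\sigma/144)^k\,[f(x^{(0)})-f^*].
\]
\end{itemize}
\end{theorem}

Neither $m$ nor $L_f$ appears in these bounds. The following special case covers the reshuffled Kaczmarz and block Gauss--Seidel iterations.

\begin{corollary}
Let $P_1,\dots,P_m$ be orthogonal projection matrices with $\sum_iP_i\succeq\sigma I$ and $\sigma\in(0,1]$. Then for every $b$,
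\[
\E\|(I-P_{\pi_m})\cdots(I-P_{\pi_1})b\|^2\le(1-\sigma/144)\|b\|^2.
\]
\end{corollary}
\begin{proof}
Write $P_i=A_iA_i^T$ with $A_i^TA_i=I$. Put $A=[A_1,\dots,A_m]$ and $f(x)=\frac12\|Ax-b\|^2$. Then $L_i=1$, and a step on block $i$ multiplies the residual by $I-P_i$. Since $AA^T\succeq\sigma I$, we have $f^*=0$ and \eqref{growth} holds. Apply Theorem~\ref{thm:rpcd}.b) with $x^{(0)}=0$.
\end{proof}

In this linear case the steps are nonexpansive, and related bounds without replacement have been obtained by stability arguments \cite{Evr25}.

\subsection{An anchored variant}
Let $\Phi(x):=f(x)+\psi(x)$ with $\psi(x)=\sum_i\psi_i(x_i)$, where the $\psi_i$ are proper, closed and convex. Algorithm~\ref{alg:anch} pulls the iterate towards the starting point before every coordinate step.

\begin{algorithm}[h]
\caption{An anchored pass from $y\in\operatorname{dom}\Phi$}\label{alg:anch}
\begin{algorithmic}
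\State Let $\beta_1,\dots,\beta_N\in(0,1]$ be given. Set $u^0=y$ and draw $\pi$.
\For{$s=1,\dots,N$}
\State $w^s=(1-\beta_s)u^{s-1}+\beta_sy$ and $i=\pi_s$.
\State Obtain $u^s$ from $w^s$ by replacing block $i$ with
\State \qquad $\argmin_{u_i}\{\langle\nabla_if(w^s),u_i\rangle+\frac{L_i}2\|u_i-y_i\|^2+\psi_i(u_i)\}$.
\EndFor
\State Return $u^N$.
\end{algorithmic}
\end{algorithm}

This is the game of Subsection~\ref{sec:game}. With $\tau=(1-\beta_{s+1})/\beta_{s+1}$ we have $w^{s+1}=(\tilde x+\tau w^s)/(1+\tau)$, where $\tilde x=y+\tau(u^s-w^s)$. So $\nabla f(w^{s+1})$ is the opponent's proximal response to a prediction that extrapolates the latest move from the anchor $y$.

\begin{proposition}\label{prop:anch}
\begin{itemize}
\item[a)] If $\beta_s=1/m$, then \eqref{onepass} holds with $(\Phi,y,u^N)$ in place of $(f,x,x^+)$. If $\Phi$ satisfies \eqref{growth}, repeated passes therefore converge at the rate in Theorem~\ref{thm:rpcd}.b).
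\item[b)] If $\psi=0$ and $\beta_s=2/(s+1)$, then $\E f(u^N)\le f(z)+5\|z-y\|_L^2$ for every $z$.
\end{itemize}
\end{proposition}

The bound in part b) does not involve $f(y)$. This is what will let us accelerate without losing a logarithmic factor.

\section{Optimal methods under random permutations}\label{sec:acc}
We now describe one outer scheme and apply it to both \eqref{cp} and \eqref{fs}.

\subsection{The outer scheme}
Let $F$ be a proper closed convex function with a minimizer $x^*$, and let $\lambda>0$. Given a center $y$, define
\begin{gather*}
F_y(x):=F(x)+\tfrac\lambda2\|x-y\|^2,\qquad p:=\argmin_xF_y(x),\\
B(x):=F(x)-F(p)-\lambda\langle y-p,x-p\rangle.
\end{gather*}
Since $\lambda(y-p)\in\partial F(p)$, we have $B\ge0$. Expanding the square gives
\begin{equation}\label{gapid}
F_y(x)-F_y(p)=B(x)+\tfrac\lambda2\|x-p\|^2.
\end{equation}
A \emph{$\lambda$-solver} takes $y$ and a reference point $\bar x\in\operatorname{dom}F$ and produces random points $u^{[0]},u^{[1]},\dots$. Each point costs $\cO(1)$ further passes, and
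\begin{equation}\label{solver}
\E F_y(u^{[j]})-F_y(p)\le\frac{4^{-j}}{44}\,\cE,\qquad\text{where }\ \cE:=\tfrac\lambda2\|y-p\|^2+B(\bar x).
\end{equation}

\begin{algorithm}[h]
\caption{The outer scheme, after \cite{CJJS22}}\label{alg:outer}
\begin{algorithmic}
\State Let $\bar x^0\in\operatorname{dom}F$ and $v^0\in\R^n$ be given.
\For{$k=0,\dots,K-1$}
\State Set $\theta_k=2/(k+4)$ and $y=(1-\theta_k)\bar x^k+\theta_kv^k$.
\State Draw $J$ independently, with $\Pr\{J=j\}=2^{-j}$ for $j\ge1$.
\State Compute $u^{[0]},\dots,u^{[J]}$ by the $\lambda$-solver with input $(y,\bar x^k)$.
\State Set $\hat p=u^{[0]}+2^J(u^{[J]}-u^{[J-1]})$.
\State Set $\bar x^{k+1}=u^{[0]}$ and $v^{k+1}=v^k-(y-\hat p)/\theta_k$.
\EndFor
\end{algorithmic}
\end{algorithm}

\begin{proposition}\label{prop:outer}
Algorithm~\ref{alg:outer} uses $\cO(K)$ passes in expectation, and
\begin{equation}\label{outerrate}
\E F(\bar x^K)-F(x^*)\le\frac{8[F(\bar x^0)-F(x^*)]+2\lambda\|v^0-x^*\|^2}{(K+3)^2}.
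\end{equation}
Suppose that $F(x)-F(x^*)$ is at least $\mu/2$ times the squared distance from $x$ to the set of minimizers, for all $x$. Then restarting the algorithm reduces the expected error by a factor $\epsilon$ in an expected number $\cO\{\sqrt{1+\lambda/\mu}\,\log(1/\epsilon)\}$ of passes.
\end{proposition}

\subsection{An optimal coordinate method}
\begin{theorem}\label{thm:acd}
Let $x^0\in\R^n$, $x^*\in X^*$ and $K\ge1$. There is a coordinate method under random permutations that uses $\cO(K)$ passes in expectation and returns $\bar x$ with
\[
\E f(\bar x)-f^*\le\frac{42\,\|x^0-x^*\|_L^2}{(K+3)^2}.
\]
Under \eqref{growth}, it finds $\bar x$ with $\E f(\bar x)-f^*\le\epsilon[f(x^0)-f^*]$ in an expected number $\cO\{\sigma^{-1/2}\log(1/\epsilon)\}$ of passes.
\end{theorem}
\begin{proof}
Rescale the blocks so that $L_i=1$, and take $F=f$ and $\lambda=1$. Then $F_y$ satisfies \eqref{smooth} with constants $2$, and it satisfies \eqref{growth} with $\sigma=1/2$ in the corresponding norm.

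By Proposition~\ref{prop:anch}.b), one anchored pass on $F_y$ from $y$ has expected error at most $10\|y-p\|^2\le20\cE$. By Theorem~\ref{thm:rpcd}.b), each subsequent RPCD pass on $F_y$ multiplies the expected error by at most $1-1/288$. Let $u^{[0]}$ be the point after $2000$ such passes, and obtain $u^{[j]}$ from $u^{[j-1]}$ by $400$ more. Since $20e^{-2000/288}<1/44$ and $e^{-400/288}<1/4$, this is a $1$-solver.

For the first claim, take $v^0=x^0$ and let $\bar x^0$ be the result of an anchored pass on $f$ from $x^0$. Then $\E f(\bar x^0)-f^*\le5\|x^0-x^*\|^2$, and \eqref{outerrate} gives the bound. The second claim is the last part of Proposition~\ref{prop:outer} with $\mu=\sigma$.
\end{proof}

\subsection{An optimal incremental gradient method}
For \eqref{fs} the $m$ players are the suppliers of \cite{LZ15}, and their prices are the component gradients. In Algorithm~\ref{alg:fs} the vector $g^s$ is the predicted total price. It is always formed relative to the prices at the start of the pass. We set
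\[
c:=2400,\qquad\lambda:=c^2\ell,\qquad\eta:=cm\ell.
\]

\begin{algorithm}[h]
\caption{Two passes on $\Psi_y$, with starting point $x^0$ and reference point $w$}\label{alg:fs}
\begin{algorithmic}
\State Use one pass to compute and store $\nabla f_1(w),\dots,\nabla f_m(w)$. Draw a new $\pi$.
\For{$s=1,\dots,N$}
\State $g^s=\sum_i\nabla f_i(w)+m[\nabla f_{\pi_s}(x^{s-1})-\nabla f_{\pi_s}(w)]$.
\State $x^s=\argmin_x\{\langle g^s,x\rangle+h(x)+\frac\lambda2\|x-y\|^2+\frac\eta2\|x-x^{s-1}\|^2\}$.
\EndFor
\State Return $u=N^{-1}\sum_{s=1}^Nx^s$.
\end{algorithmic}
\end{algorithm}

\begin{proposition}\label{prop:fs}
Define $p$ and $B$ from $F=\Psi$, and let $w\in\operatorname{dom}\Psi$. Then
\[
\E\Psi_y(u)-\Psi_y(p)\le\tfrac1{44}\big[\tfrac\lambda2\|x^0-p\|^2+B(w)\big].
\]
\end{proposition}

\begin{theorem}\label{thm:fs}
Let $x^0\in\operatorname{dom}\Psi$ and $K\ge1$, and let $x^*$ solve \eqref{fs}. There is an incremental gradient method under random permutations that uses $\cO(K)$ passes in expectation and returns $\bar x$ with
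\[
\E\Psi(\bar x)-\Psi^*=\cO\big\{[\Psi(x^0)-\Psi^*+\ell\|x^0-x^*\|^2]/K^2\big\}.
\]
If $\Psi$ is $\mu$-strongly convex, it finds $\bar x$ with $\E\Psi(\bar x)-\Psi^*\le\epsilon[\Psi(x^0)-\Psi^*]$ using an expected number \eqref{opt} of component gradients.
\end{theorem}
\begin{proof}
Let $u^{[0]}$ be the output of Algorithm~\ref{alg:fs} with starting point $y$ and the solver's reference point. Let $u^{[j]}$ be its output when both points equal $u^{[j-1]}$. By Proposition~\ref{prop:fs} and \eqref{gapid}, this is a $\lambda$-solver. Apply Proposition~\ref{prop:outer} with $\bar x^0=v^0=x^0$, and note that $m\sqrt{\ell/\mu}=\sqrt{m\kappa}$.
\end{proof}

\subsection{Lower complexity bound}\label{sec:lower}
The linear rates in Theorems~\ref{thm:acd} and \ref{thm:fs} match a lower bound that follows from the worst-case inst2ance in \cite[Section 3.3]{LZ15}. For $Q\ge16$, that instance is the separable quadratic $\Psi(x)=\sum_i[f_i(x_i)+\frac\mu2\|x_i\|^2]$. Each $f_i$ has a tridiagonal Hessian with spectrum in $[0,\mu(Q-1)]$ and a linear term on its first entry only. The $j$th entry of each block of the solution is $q^j$, where $q=(\sqrt Q-1)/(\sqrt Q+1)$. The instance has the form \eqref{cp} with $\sigma=1/Q$, and the form \eqref{fs} with $\ell/\mu=Q-1$.

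Consider a method that starts at $0$ and stays in the span of the gradients it has seen. After $k$ passes, only the first $k$ entries of each block can be nonzero. For sufficiently long blocks this gives $\|x-x^*\|^2\ge\frac12q^{2k}\|x^*\|^2$, and hence
\[
\Psi(x)-\Psi^*\ge\frac{q^{2k}}{2Q}[\Psi(0)-\Psi^*].
\]
Such methods therefore need $\Omega\{\sqrt Q\log(1/\epsilon)\}$ passes when $\epsilon\le Q^{-2}$. By Markov's inequality, the same holds for the expected number of passes. Lower bounds for \eqref{fs} without the span assumption are given in \cite{WS16}.

\section{Complexity analysis}\label{sec:analysis}
Subsection~\ref{sec:tools} develops the tools for coordinate methods, and Subsection~\ref{sec:cdproofs} uses them to prove Theorem~\ref{thm:rpcd} and Proposition~\ref{prop:anch}. Subsections~\ref{sec:outerproof} and \ref{sec:fsproof} prove Propositions~\ref{prop:outer} and \ref{prop:fs}.

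\subsection{Some basic tools}\label{sec:tools}
Algorithms~\ref{alg:rpcd} and \ref{alg:anch} are invariant under rescaling of the blocks. In this subsection and the next we therefore assume that $L_i=1$ for all $i$.

For random vectors $a$ and $b$ that depend on $\pi$, define a semi-inner product and a seminorm through the \emph{last} block of the permutation:
\[
(a,b):=\E\langle a_{\pi_m},b_{\pi_m}\rangle,\qquad|a|^2:=(a,a).
\]
Given $\pi_1,\dots,\pi_t$ with $t<m$, both $\pi_{t+1}$ and $\pi_m$ are uniform on $R_t$. Hence, if $a$ and $b$ are determined by $\pi_1,\dots,\pi_t$, then
\begin{equation}\label{exch}
\E\langle a_{\pi_{t+1}},b_{\pi_{t+1}}\rangle=(a,b),\qquad\E\langle a,b_{R_t}\rangle=(m-t)(a,b).
\end{equation}
For a deterministic vector $a$ we have $|a|^2=\|a\|^2/m$.

The first lemma bounds the cost of adding prediction errors to a point.

\begin{lemma}\label{lem:mart}
Let $\xi^1,\dots,\xi^t$ be predictable, and put
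\begin{equation}\label{defM}
M^t:=\sum_{s=1}^t\Big(\xi^s_{\pi_s}-\frac{1}{m-s+1}\,\xi^s_{R_{s-1}}\Big).
\end{equation}
Then $\E f(z+M^t)\le f(z)+\frac12\sum_{s=1}^t|\xi^s|^2$ for every deterministic $z$.
\end{lemma}
\begin{proof}
Let $\E_s$ denote expectation given $\pi_1,\dots,\pi_{s-1}$, and put $X=\xi^s_{\pi_s}$. The $s$th term of \eqref{defM} is $X-\E_sX$. The point $b:=z+M^{s-1}-\E_sX$ is determined by $\pi_1,\dots,\pi_{s-1}$, and $X$ is supported on one block. By \eqref{smooth} and then by convexity,
\begin{align*}
\E_sf(z+M^s)=\E_sf(b+X)&\le f(b)+\langle\nabla f(b),\E_sX\rangle+\tfrac12\E_s\|X\|^2\\
&\le f(z+M^{s-1})+\tfrac12\E_s\|X\|^2.
\end{align*}
Take expectations, use \eqref{exch}, and sum over $s$.
\end{proof}

The second lemma chooses the prediction errors so that they reproduce every move already made.

\begin{lemma}\label{lem:transport}
Let $x^0$ and $z$ be deterministic, let $d^1,d^2,\dots$ be predictable, and let $x^s=x^{s-1}+d^s_{\pi_s}$. For $0\le t<m$ define
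\[
S^t:=m(x^0-z)+\sum_{s=1}^td^s,\qquad r^t:=\frac{S^t}{m-t}.
\]
Then
\begin{equation}\label{transport}
\E f\big(x^t-r^t_{R_t}\big)\le f(z)+\tfrac12\sum_{s=1}^t|d^s+r^s|^2.
\end{equation}
\end{lemma}
\begin{proof}
The sequence $\xi^s:=d^s+r^s$ is predictable. From $(m-s)r^s=(m-s+1)r^{s-1}+d^s$ we obtain
\[
\xi^s=(m-s+1)(r^s-r^{s-1}).
\]
Define $M^t$ by \eqref{defM} with this sequence. Then
\begin{align*}
M^s-M^{s-1}&=d^s_{\pi_s}+r^s_{\pi_s}-r^s_{R_{s-1}}+r^{s-1}_{R_{s-1}}\\
&=(x^s-r^s_{R_s})-(x^{s-1}-r^{s-1}_{R_{s-1}}),
\end{align*}
because $R_{s-1}$ is the disjoint union of $R_s$ and $\{\pi_s\}$. Also $x^0-r^0_{R_0}=z$. Summing over $s$ gives $x^t-r^t_{R_t}=z+M^t$, and Lemma~\ref{lem:mart} applies.
\end{proof}

\subsection{Proof of the results on coordinate descent}\label{sec:cdproofs}
\begin{proof}[Proof of Theorem~\ref{thm:rpcd}]
Fix $z$. Put $e:=z-x^0$ and $d^s:=-\nabla f(x^{s-1})$, so that Lemma~\ref{lem:transport} applies to the iterates of Algorithm~\ref{alg:rpcd}. Let $G:=\frac12\sum_{s=1}^N|d^s|^2$. By \eqref{smooth}, step $s$ decreases $f$ by at least $\frac12\|d^s_{\pi_s}\|^2$. Moreover, different steps change different blocks. Hence \eqref{exch} gives
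\begin{equation}\label{Gbounds}
G\le f(x^0)-\E f(x^+),\qquad G=\tfrac12\E\|x^N-x^0\|^2.
\end{equation}

Let $0\le t\le N-1$. By convexity,
\[
f(x^t)\le f(x^t-r^t_{R_t})-\langle d^{t+1},r^t_{R_t}\rangle.
\]
Taking expectations and using \eqref{exch} and \eqref{transport}, we obtain
\begin{equation}\label{key}
\E f(x^t)\le f(z)+\tfrac12\sum_{s=1}^t|d^s+r^s|^2-(d^{t+1},S^t).
\end{equation}
We bound the averages of the last two terms over $t=0,\dots,N-1$.

We have $|S^0|^2=m\|e\|^2$. For $s<m/2$, the Cauchy--Schwarz inequality gives
\[
|S^s|^2\le2m\|e\|^2+2s\sum_{j=1}^s|d^j|^2\le2m(\|e\|^2+G),
\]
and so $|r^s|^2\le\frac8m(\|e\|^2+G)$. Therefore
\[
\tfrac12\sum_{s=1}^t|d^s+r^s|^2\le2G+\tfrac{8t}m(\|e\|^2+G).
\]
The average of $t$ is at most $m/4$, so this term has average at most $4G+2\|e\|^2$.

The last term of \eqref{key} telescopes, because
\[
-(d^{t+1},S^t)=\tfrac12\big(|S^t|^2-|S^{t+1}|^2+|d^{t+1}|^2\big).
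\]
Its average is at most $(\frac m2\|e\|^2+G)/N\le\|e\|^2+G$.

Since $f(x^+)\le f(x^t)$ for all $t$, averaging \eqref{key} yields
\begin{equation}\label{main}
\E f(x^+)\le f(z)+3\|z-x^0\|^2+5G.
\end{equation}
Together with the first relation in \eqref{Gbounds}, this proves \eqref{onepass}.

Now let $x^*$ be the minimizer nearest to $x$, and let $\theta\in[0,1]$. Taking $z=x+\theta(x^*-x)$ in \eqref{onepass} and using convexity, we get
\begin{equation}\label{rec}
\E f(x^+)-f^*\le(1-\tfrac\theta6)[f(x)-f^*]+\tfrac{\theta^2}2\|x-x^*\|^2.
\end{equation}
Under \eqref{growth}, the choice $\theta=\sigma/12$ makes the right-hand side at most $(1-\sigma/144)[f(x)-f^*]$. This proves b).

For a), put $\delta_k:=\E f(x^{(k)})-f^*$. All iterates stay in the initial level set. Hence \eqref{main} with $z\in X^*$ and the second relation in \eqref{Gbounds} give $\delta_1\le3D^2+\frac52D^2\le72D^2/12$. If $\delta_k\le72D^2/(k+11)$, then \eqref{rec} with $\theta=12/(k+12)$ gives
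\[
\delta_{k+1}\le\frac{72D^2}{k+12}\Big(\frac{k+10}{k+11}+\frac1{k+12}\Big)\le\frac{72D^2}{k+12}.
\]
The claim follows by induction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:anch}]
Fix $z\in\operatorname{dom}\Phi$. Put $e:=z-y$ and $z^t:=y+\frac m{m-t}e_{R_t}$. Apply Lemma~\ref{lem:transport} with $x^0=y$ and $d^s=0$. For $t\le N-1$ it gives
\begin{equation}\label{comp}
\E f(z^t)\le f(z)+\tfrac12\sum_{s=1}^t\frac{m\|e\|^2}{(m-s)^2}\le f(z)+\|e\|^2.
\end{equation}
Let $g:=\nabla f(w^s)$, which is determined by $\pi_1,\dots,\pi_{s-1}$. Convexity gives
\begin{align*}
f(w^s)&\le(1-\beta_s)f(u^{s-1})+\beta_sf(z^{s-1})-\beta_s\langle g,z^{s-1}-y\rangle,\\
\psi(w^s)&\le(1-\beta_s)\psi(u^{s-1})+\beta_s\psi(y).
\end{align*}
By \eqref{exch} and \eqref{comp}, it follows that
\begin{equation}\label{anch1}
\E\Phi(w^s)\le(1-\beta_s)\E\Phi(u^{s-1})+\beta_s[f(z)+\psi(y)+\|e\|^2]-m\beta_s(g,e).
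\end{equation}

Block $i=\pi_s$ has not been changed before step $s$, so $w^s_i=y_i$. We use \eqref{smooth} and compare the minimizer that defines $u^s$ with the candidate $y_i+m\beta_se_i$. In case a) this candidate is $z_i$, and in case b) we have $\psi=0$. As $\pi_s$ is uniform on $\{1,\dots,m\}$, in both cases
\begin{equation}\label{anch2}
\E\Phi(u^s)\le\E\Phi(w^s)+m\beta_s(g,e)+\tfrac{m\beta_s^2}2\|e\|^2+\beta_s[\psi(z)-\psi(y)].
\end{equation}
Put $\Delta_s:=\E\Phi(u^s)-\Phi(z)$. Adding \eqref{anch1} and \eqref{anch2} gives
\begin{equation}\label{anch3}
\Delta_s\le(1-\beta_s)\Delta_{s-1}+\big(\beta_s+\tfrac m2\beta_s^2\big)\|e\|^2.
\end{equation}

In case a), let $\rho:=1-(1-1/m)^N\ge1-e^{-1/2}>1/6$. Iterating \eqref{anch3} and minimizing over $z$, we get
\[
\E\Phi(u^N)\le(1-\rho)\Phi(y)+\rho\min_z\{\Phi(z)+\tfrac32\|z-y\|^2\}.
\]
The minimum is at most $\Phi(y)$, so \eqref{onepass} follows. The linear rate was derived above from \eqref{onepass}, convexity and \eqref{growth} alone.

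In case b), multiply \eqref{anch3} by $A_s:=s(s+1)/2$ to get $A_s\Delta_s\le A_{s-1}\Delta_{s-1}+(s+m)\|e\|^2$. Summing over $s$ gives $\Delta_N\le(1+\frac{2m}{N+1})\|e\|^2\le5\|e\|^2$.
\end{proof}

\subsection{Analysis of the outer scheme}\label{sec:outerproof}
\begin{proof}[Proof of Proposition~\ref{prop:outer}]
Since $\E J=2$, an iteration takes $\cO(1)$ passes in expectation. Fix $k$, condition on the earlier iterations, and write $\theta=\theta_k$ and $g=\lambda(y-p)$.

By \eqref{gapid} and \eqref{solver}, $\frac\lambda2\E\|u^{[j]}-p\|^2\le4^{-j}\cE/44$. Minkowski's inequality then gives $\frac\lambda2\E\|u^{[j]}-u^{[j-1]}\|^2\le9\cdot4^{-j}\cE/44$. Consequently
\[
\E\hat p=\lim_{j\to\infty}\E u^{[j]}=p,\qquad
\tfrac\lambda2\E\|\hat p-p\|^2\le\Big(2+2\sum_{j\ge1}2^j\cdot9\cdot4^{-j}\Big)\frac{\cE}{44}=\frac{20}{44}\cE.
\]
It follows that
\begin{equation}\label{o1}
\tfrac{\lambda\theta^2}2\E\|v^{k+1}-x^*\|^2\le\tfrac{\lambda\theta^2}2\|v^k-x^*\|^2-\theta\langle g,v^k-x^*\rangle+\tfrac\lambda2\|y-p\|^2+\tfrac{20}{44}\cE.
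\end{equation}
Next,
\[
F(u^{[0]})-F(p)=B(u^{[0]})+\langle g,u^{[0]}-p\rangle\le B(u^{[0]})+\lambda\|u^{[0]}-p\|^2+\tfrac\lambda4\|y-p\|^2.
\]
By \eqref{gapid} and \eqref{solver}, this implies
\begin{equation}\label{o2}
\E F(\bar x^{k+1})\le F(p)+\tfrac\lambda4\|y-p\|^2+\tfrac2{44}\cE.
\end{equation}
Finally, we have $F(p)=F(\bar x^k)-B(\bar x^k)+\langle g,p-\bar x^k\rangle$ and $F(p)\le F(x^*)+\langle g,p-x^*\rangle$. Combining these with weights $1-\theta$ and $\theta$ gives
\begin{equation}\label{o3}
F(p)\le(1-\theta)[F(\bar x^k)-B(\bar x^k)]+\theta F(x^*)-\lambda\|y-p\|^2+\theta\langle g,v^k-x^*\rangle.
\end{equation}
Add \eqref{o1}--\eqref{o3}. The error terms sum to $\frac12\cE-\frac\lambda4\|y-p\|^2-(1-\theta)B(\bar x^k)$, which is nonpositive because $\theta\le\frac12$. With $\delta_k:=\E F(\bar x^k)-F(x^*)$ and full expectations, we obtain
\[
\frac{\delta_{k+1}}{\theta_k^2}+\frac\lambda2\E\|v^{k+1}-x^*\|^2\le\frac{1-\theta_k}{\theta_k^2}\,\delta_k+\frac\lambda2\E\|v^k-x^*\|^2.
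\]
Since $(1-\theta_k)/\theta_k^2\le1/\theta_{k-1}^2$ and $(1-\theta_0)/\theta_0^2=2$, this yields \eqref{outerrate}.

For the last claim, take $v^0=\bar x^0$ and let $x^*$ be the nearest minimizer. Then $\delta_K\le(8+4\lambda/\mu)\delta_0/K^2$. So $K=\lceil4\sqrt{1+\lambda/\mu}\,\rceil$ iterations halve the expected error, and $\lceil\log_2(1/\epsilon)\rceil$ restarts suffice.
\end{proof}

\subsection{Analysis of the incremental gradient passes}\label{sec:fsproof}
\begin{proof}[Proof of Proposition~\ref{prop:fs}]
Put
\[
\phi_i(x):=f_i(x)-f_i(p)-\langle\nabla f_i(p),x-p\rangle,\qquad\phi:=\textstyle\sum_i\phi_i.
\]
Thus $\phi_i(x)$ is the Bregman distance of the conjugate of $f_i$ between the prices $\nabla f_i(x)$ and $\nabla f_i(p)$. It is convex, nonnegative and $\ell$-smooth, and it vanishes at $p$. Hence
\begin{equation}\label{self}
\|\nabla\phi_i(x)\|^2\le2\ell\phi_i(x),\qquad\phi_i(x')\le2\phi_i(x)+\ell\|x'-x\|^2.
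\end{equation}
The function $\chi:=\Psi_y-\Psi_y(p)-\phi$ is $\lambda$-strongly convex, and the optimality of $p$ shows that its minimum is $\chi(p)=0$. The convexity of $h$ gives $W:=\phi(w)\le B(w)$. Define
\[
\omega_s:=m\,\E\phi_{\pi_s}(x^{s-1}),\qquad\nu_s:=\tfrac\eta4\E\|x^s-x^{s-1}\|^2,\qquad\chi_s:=\E\chi(x^s).
\]
A bar will denote the average over $s=1,\dots,N$. We first bound $\bar\omega$, which concerns only the suppliers that have not yet acted. We then extend the bound to all suppliers.

\smallskip
\emph{Step 1.} Let $b_i:=\nabla\phi_i(w)$, so that $\sum_i\|b_i\|^2\le2\ell W$. Write
\[
\hat g^s:=g^s-\textstyle\sum_i\nabla f_i(p)=m\nabla\phi_{\pi_s}(x^{s-1})+\zeta^s,\qquad\zeta^s:=\sum_ib_i-mb_{\pi_s}.
\]
Since $\E\|\zeta^s\|^2\le m\sum_i\|b_i\|^2$, relation \eqref{self} gives
\begin{equation}\label{var}
\E\|\hat g^s\|^2\le4m\ell(\omega_s+W).
\end{equation}
The point $x^s$ minimizes the $(\eta+\lambda)$-strongly convex function $\langle\hat g^s,x\rangle+\chi(x)+\frac\eta2\|x-x^{s-1}\|^2$. Comparing it with $p$ and applying Young's inequality, we get
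\begin{equation}\label{three}
\begin{split}
\langle\hat g^s,x^{s-1}-p\rangle+\chi(x^s)&+\tfrac\eta4\|x^s-x^{s-1}\|^2\\
&\le\tfrac\eta2\|x^{s-1}-p\|^2-\tfrac{\eta+\lambda}2\|x^s-p\|^2+\tfrac1\eta\|\hat g^s\|^2.
\end{split}
\end{equation}
By convexity, $m\,\E\langle\nabla\phi_{\pi_s}(x^{s-1}),x^{s-1}-p\rangle\ge\omega_s$.

Given $\pi_1,\dots,\pi_{s-1}$, the mean of $\zeta^s$ is
\[
\sum_ib_i-\frac m{m-s+1}\sum_{i\in R_{s-1}}b_i.
\]
This vector is zero for $s=1$. In general it is the error of a sample of more than $m/2$ of the deterministic vectors $b_i$, drawn without replacement. Its second moment is at most that of sampling with replacement, and hence at most $2\sum_i\|b_i\|^2\le4\ell W$. For $s\ge2$ we therefore have
\[
\E\langle\zeta^s,x^{s-1}-p\rangle\ge-\tfrac\lambda2\E\|x^{s-1}-p\|^2-\tfrac{2\ell}\lambda W.
\]
Now take expectations in \eqref{three}, use \eqref{var}, and average over $s$. The squared distances to $p$ telescope. Since $4m\ell/\eta=4/c\le1/2$, $2\ell/\lambda\le1/c$ and $\eta/(2N)\le\lambda/c$, we obtain
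\begin{equation}\label{online}
\tfrac12\bar\omega+\bar\chi+\bar\nu\le\tfrac\lambda c\|x^0-p\|^2+\tfrac5cW.
\end{equation}

\smallskip
\emph{Step 2.} We have $\E\phi(x^{s-1})=\sum_{j=1}^m\E\phi_{\pi_j}(x^{s-1})$, and each term with $j\ge s$ equals $\omega_s/m$. Fix $j<s$. Let primes refer to the run in which $\pi_j$ and $\pi_s$ are exchanged. The exchanged permutation is uniform, so
\[
\E\phi_{\pi_j}(x^{s-1})=\E\phi_{\pi_s}(x'^{\,s-1}).
\]
The two runs agree before step $j$. Since proximal mappings are nonexpansive, $\|x^j-x'^{\,j}\|\le\|\hat g^j-\hat g'^{\,j}\|/\eta$. Steps $j+1,\dots,s-1$ apply the same maps in both runs. These maps are nonexpansive, because $I-\frac m\eta\nabla f_i$ is nonexpansive when $m\ell/\eta\le2$. By \eqref{var},
\[
\ell\,\E\|x^{s-1}-x'^{\,s-1}\|^2\le\frac{4\ell}{\eta^2}\E\|\hat g^j\|^2\le\frac{16}{c^2m}(\omega_j+W).
\]
Using \eqref{self} and summing over $j$, we get
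\[
\E\phi(x^{s-1})\le2\omega_s+\tfrac{16}{c^2}(\bar\omega+W).
\]
By \eqref{self} again, $\E\phi(x^s)\le2\E\phi(x^{s-1})+\nu_s$, as $m\ell\le\eta/4$. Hence the average of $\E\phi(x^s)$ is at most $5\bar\omega+\bar\nu+\frac4cW$. The convexity of $\Psi_y$ and \eqref{online} now give
\[
\E\Psi_y(u)-\Psi_y(p)\le5\bar\omega+\bar\nu+\bar\chi+\tfrac4cW\le\tfrac{10\lambda}c\|x^0-p\|^2+\tfrac{54}cW.
\]
Since $54/c<1/44$ and $W\le B(w)$, the proof is complete.
\end{proof}

\section{Concluding remarks}\label{sec:end}
We have shown that drawing a new permutation for every pass costs at most an absolute constant factor relative to independent uniform sampling. This holds for ordinary coordinate descent on smooth convex functions, and for the optimal complexity of coordinate and incremental gradient methods in the Euclidean setting.

We have not shown that permutations are ever faster than independent sampling. Our constants are not optimized, and those of the accelerated methods are too large for practical use. For a separable nonsmooth term we treat the damped pass, but neither undamped proximal RPCD nor an accelerated version. Finally, all proofs use a fresh permutation in each pass. It would be interesting to know which of the bounds survive when the order is shuffled only once.

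\end{document}
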